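\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title{How much mass can AdS hold without collapsing?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
I prove that a spherically symmetric self-gravitating massless scalar field in $\mathrm{AdS}_{d+1}$ must collapse if its mass exceeds an explicit constant, whatever the shape of the initial data. In $\mathrm{AdS}_3$ every smooth solution with $M>1+e^{-2}\approx1.135$ settles down to the BTZ black hole of the same mass. For $d\ge3$ the constant is $4d/((d-1)^2(d+2))$, and the solution settles down to the Schwarzschild-AdS black hole unless it becomes singular in finite boundary time. In $\mathrm{AdS}_3$ the constant cannot be lowered to the black hole threshold $M=1$. For every mass between $1$ and $1.095$ there are infinitely many eternal horizonless solutions with a complex field, and there are solutions with a real field that avoid collapse for arbitrarily long times.
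\end{abstract}

\section*{Introduction}

Energy cannot leave an asymptotically Anti-de Sitter (AdS) spacetime with a reflecting boundary, so it has infinitely many chances to form a black hole. In his review \cite{b} Bizo\'n presented the numerical and perturbative case that, for a massless scalar field in $\mathrm{AdS}_{d+1}$ with $d\geq3$, a large class of arbitrarily small perturbations does collapse \cite{br}. For $d=2$ black holes exist only above the mass $M=1$, and small perturbations were conjectured to be turbulent but globally regular \cite{bj}. The review ends by asking whether every solution with $M>1$ evolves into a black hole.

Several parts of this picture have since been made rigorous. Moschidis proved the instability of AdS for massless Vlasov matter \cite{mos}. For the scalar field in $d=2$, Cicortas proved that solutions with $M<1$ stay regular and that naked singularities are not generic \cite{c}. Cicortas and Rodnianski constructed locally naked singularities at the threshold of collapse \cite{cr}. However, the proofs of collapse that I know of require specially prepared data, or mass concentrated in a thin annulus \cite{ch,c}. Some restriction is necessary, because there is strong evidence for time-periodic solutions and boson stars which never collapse \cite{mr,bll}. In $d=2$, simulations slightly above $M=1$ show bounces followed by collapse \cite{pc,slms}, and the expectation has been that all the mass ends up in a black hole whenever $M>1$ (see e.g.\ \cite{jg}).

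Here I show that above an explicit mass no assumption on the profile is needed, and I identify the endstate (Theorem~\ref{t1}). For $d=2$ this answers Bizo\'n's question in the affirmative for $M>1+e^{-2}$. I then show that for $1<M<M_*\approx1.096$ the answer is negative for a complex field (Theorem~\ref{t2}), and that for a real field collapse can be postponed at will (Theorem~\ref{t3}). These results concern finite masses. They do not settle the small data conjectures of \cite{b}.

\section*{Self-gravitating scalar field in AdS}

I use the model and units of \cite{b}: the AdS radius is $1$, $8\pi G=d-1$, and
\[
g=\frac1{\cos^2x}\left(-Ae^{-2\delta}dt^2+A^{-1}dx^2+\sin^2x\,d\omega^2\right),\qquad 0\le x<\frac\pi2 .
\]
The coordinate $t$ is the boundary time, so $\delta=0$ at infinity. The field $\phi$ may be real or complex. In the complex case a product $ab$ of field variables means $\mathrm{Re}(a\bar b)$.

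Let $r=\tan x$, write a prime for $\partial_r$, and put
\[
N=e^{-\delta},\quad f=(1+r^2)A,\quad F=fN,\quad P=r^d+r^{d-2},\quad m=P-r^{d-2}f,\quad G=r^{d-2}F .
\]
Then $g=-fN^2dt^2+f^{-1}dr^2+r^2d\omega^2$, and radial light rays obey $dr/dt=\pm F$. Define
\[
\Phi=\phi',\quad \Pi=\phi_t/F,\quad \kappa=r(\Pi^2+\Phi^2),\quad j=2r\Pi\Phi,\quad S=F(\Pi^2-\Phi^2),
\]
so that $|j|\le\kappa$ and $|S|\le F\kappa/r$. The Einstein-scalar equations read
\begin{equation}\label{eqs}
\Pi_t=r^{1-d}(r^{d-1}F\Phi)',\qquad N'=\kappa N,\qquad m'=(P-m)\kappa,\qquad m_t=(P-m)Fj .
\end{equation}

By a \emph{solution} I mean one that is smooth on $[0,T)\times[0,\pi/2]$, has a regular center and $A>0$, and satisfies the Dirichlet condition $\phi=O(\cos^dx)$. Thus $\Phi=O(r^{-d-1})$, $\Pi=O(r^{-d-2})$ and $1-N=O(r^{-2d})$. The boundary terms at infinity that are dropped below vanish for this reason. As in \cite{b}, I take from the literature that smooth compatible data generate a unique solution for a short time (see \cite{hs1}, and \cite{c} for $d=2$).

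Both $N$ and $m$ are nondecreasing in $r$, with $0<N\le1$ and $0\le m\le M$. Here $M=m(t,\infty)$ is the conserved mass. The constraints give $G'=P'N$. Since $P-G=P(1-N)+Nm\to M$ at infinity,
\begin{equation}\label{mass}
M=P(0)-G(0)+\int_0^\infty P'(1-N)\,dr .
\end{equation}
For $d=2$ we have $P(0)=1$ and $G(0)=N(t,0)$. For $d\ge3$ both vanish.

With $h=r^{2-d}P'$ we have $F'+(d-2)F/r=hN$, and direct differentiation gives the balance laws
\begin{align}
\kappa_t&=(Fj)'+hNj,\label{kt}\\
j_t&=(F\kappa)'+hN\kappa-(d-1)S,\label{jt}\\
(r^{d-1}\phi\Pi)_t&=(r^{d-1}F\phi\Phi)'+r^{d-1}S.\label{pt}
\end{align}
The Schwarzschild-AdS black hole (BTZ for $d=2$) has $m\equiv M$ and $N\equiv1$. Its horizon radius $R_M$ is the positive root of $P(R_M)=M$.

\section*{Global existence in $\mathrm{AdS}_3$}

In three dimensions the redshift cannot diverge in finite boundary time, whatever the mass. Let $c=AN=F/(1+r^2)$ be the speed of light in the coordinate $x$.

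\begin{lemma}\label{l1}
Let $d=2$. Every solution exists for all $t\ge0$ and satisfies
\begin{equation}\label{low}
|F_t/F|\le2\sqrt M,\qquad \min(A,N)\ge c\ge N(t,0)\ge N(0,0)\,e^{-2\sqrt M t}.
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{kt} gives $(\log N)_t=Fj-\int_r^\infty2rNj\,dr$, and \eqref{eqs} gives $(\log f)_t=-Fj$. Hence $\lambda:=F_t/F=-\int_r^\infty2rNj\,dr$. Since $0\le1-N\le1$,
\[
|\lambda|\le\int_0^\infty2rN'dr=2\int_0^\infty(1-N)\,dr\le2\Big(\int_0^\infty2r(1-N)\,dr\Big)^{1/2}\le2\sqrt M .
\]
Together with $F'=2rN$ and $F(t,0)=N(t,0)$ this proves \eqref{low}.

The lower bound on $A$ excludes the central singularities described in \cite{c}, at which $m\to1$. Here is a direct proof of continuation. Let $U=(c\phi_x,\phi_t)$ and let $\|\cdot\|$ be the norm of $L^2(\tan x\,dx)$. Then $\|U\|^2\le M$ and
\[
(U/c)_t=\mathcal DU:=\big(\partial_xU_2,\ \cot x\,\partial_x(\tan x\,U_1)\big),
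\]
where $\mathcal D$ is skew-symmetric. In these variables
\begin{equation}\label{lam}
\lambda=\frac{c_t}c=-\int_x^{\pi/2}\frac{4\sin^2x\,U_1U_2}{cA}\,dx,\qquad \Big(\frac1A\Big)_t=\frac{2\sin x\cos x\,U_1U_2}{cA}.
\end{equation}
Integrating $\partial_x(\tan x\,U_1\cdot\cos^2x\,\tilde U_2)$ gives, for any two such vectors,
\begin{equation}\label{bil}
\sup|\sin x\cos x\,U_1\tilde U_2|\le\|\mathcal DU\|\|\tilde U\|+\|U\|\|\mathcal D\tilde U\|+\|U\|\|\tilde U\|.
\end{equation}

Suppose that $T<\infty$, and that $\|\partial_t^iU\|$, $\sup|\partial_t^i\lambda|$ and $\sup|\partial_t^iA^{-1}|$ are bounded on $[0,T)$ for $i<k$. This is true for $k=1$. Put $X=1+\|\partial_t^kU\|$. By the equation for $U$, the norm $\|\mathcal D\partial_t^iU\|$ is bounded for $i<k-1$ and is $O(X)$ for $i=k-1$. Then \eqref{lam}, \eqref{bil} and $\sin^2x\le\tan x$ show that $\partial_t^kA^{-1}$ and $\partial_t^k\lambda$ are $O(X)$ uniformly in $x$. Therefore
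\[
c^{-1}\partial_t^{k+1}U=\mathcal D\partial_t^kU+\text{(terms of norm }O(X)).
\]
Pairing with $\partial_t^kU$ and using Gronwall's inequality bounds $X$, which closes the induction.

Integrating the wave equation and the constraints in $x$ from the endpoints converts these bounds into bounds on all space derivatives. So the solution extends smoothly to $t=T$, and it can be continued.
\end{proof}

\section*{Collapse in $\mathrm{AdS}_{d+1}$ at large mass}

Set
\[
M_2=1+e^{-2},\qquad M_d=\frac{4d}{(d-1)^2(d+2)}\quad(d\ge3).
\]
Thus $M_3=3/5$ and $M_4=8/27$. All these numbers are below the Hawking-Page mass $M=2$, and $M_d\to0$ as $d\to\infty$.

\begin{theorem}\label{t1}
Let $d\ge2$ and consider any solution, real or complex, with $M>M_d$. If $d\ge3$, assume that it does not break down at a finite time $t$. Then the following hold.
\begin{itemize}
\item[(a)] $N(t,r_0)\le Ce^{-\gamma t}$. Here $r_0,\gamma>0$ depend only on $d$ and $M$, and $C$ depends also on $\inf A(0,\cdot)$.
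\item[(b)] For every $r>R_M$ the mass $M-m(t,r)$ outside the radius $r$ is integrable in $t$ and tends to zero. The functions $A$ and $\delta$ converge, uniformly on $[r,\infty)$, to those of the black hole of mass $M$. In particular $\inf A(t,\cdot)\to0$.
\item[(c)] For every $r<R_M$, no causal curve that starts inside the radius $r$ at a sufficiently late time reaches infinity. Outgoing rays from $r>R_M$ do reach infinity. Thus there is an event horizon, and its radius tends to $R_M$.
\end{itemize}
\end{theorem}

The proof rests on a virial argument, in the spirit of Glassey's proof of blowup for the nonlinear Schr\"odinger equation \cite{gl}.

\step{The virial identity.} For a function $\psi(r)$ let
\[
V_\psi=\int_0^\infty\psi\,r^{d-1}\big(j+(d-1)\phi\Pi\big)\,dr .
\]
The terms with $S$ in \eqref{jt} and \eqref{pt} cancel, leaving
\begin{equation}\label{vir}
\dot V_\psi=\int_0^\infty\psi\big(rP'N-(d-1)G\big)\kappa\,dr-\int_0^\infty\psi'r^{d-1}F\big(\kappa+(d-1)\phi\Phi\big)\,dr .
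\end{equation}
For $\psi=1$ the right side turns out to depend only on the lapse $N$, and it is bounded below in terms of the mass. Write $V=V_1$.

\begin{lemma}\label{l2}
Every solution satisfies $\dot V\ge(M-M_d)/(d-1)$.
\end{lemma}

\begin{proof}
Use $N\kappa=N'$ in the first term of \eqref{vir} and $\kappa=(\log N)'$ in the second. Integrate by parts, using $G'=P'N$. With $Q=r^d-r^{d-2}$ we have $Q'=(rP')'-(d-1)P'$, so
\[
\dot V=\int_0^\infty Q'(1-N)\,dr+(d-1)\int_0^\infty P'\,(1-N+N\log N)\,dr+(d-1)\,G(0)\log N(t,0).
\]
Note that $1-N+N\log N\ge\frac12(1-N)^2$ for $0<N\le1$.

If $d=2$, then $Q'=P'$. With $N_0=N(t,0)$, formula \eqref{mass} gives
\[
\dot V\ge M-1+N_0(1+\log N_0)\ge M-1-e^{-2}.
\]

If $d\ge3$, then $G(0)=0$ and
\[
Q'-\frac{P'}{d-1}=-\frac{d(d-2)}{d-1}\,r^{d-3}(1-r^2).
\]
Subtract $M/(d-1)$ from $\dot V$ using \eqref{mass}, and minimize the integrand over $1-N\ge0$ at each $r$. Only $r<1$ contributes. Since $P'\ge(d-2)r^{d-3}$,
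\[
\dot V-\frac M{d-1}\ge-\frac{d^2(d-2)}{2(d-1)^3}\int_0^1r^{d-3}(1-r^2)^2dr .
\]
The integral equals $8/((d-2)d(d+2))$, so the right side is $-M_d/(d-1)$.
\end{proof}

\step{Collapse of the lapse.} To prove (a), let
\[
I=\int_0^\infty r^{d-2}\kappa\,dr=\int_0^\infty\frac{m'}f\,dr,\qquad J=\int_0^\infty r^d\kappa\,dr .
\]
The Cauchy-Schwarz inequality and Hardy's inequality $\int r^{d-1}\phi^2\le\frac4{d^2}\int r^{d+1}\Phi^2$ give
\begin{equation}\label{VIJ}
|V|\le3\sqrt{IJ}.
\end{equation}
By \eqref{kt}, $\dot I=\int\big(P'-(d-2)r^{d-3}f\big)Nj\,dr$. Since $0<f\le1+r^2$, the bracket lies between $0$ and $P'$. Also $\int r^dN'dr\le M$ by \eqref{mass}. Hence
\[
|\dot I|\le\int_0^\infty P'N'dr\le(2d-2)\int_0^\infty(1+r^d)N'dr\le\beta:=(2d-2)(1+M).
\]

Let $R=(2M)^{1/d}$. For $r\ge R$ we have $P-m\ge r^d/2$, so $r^d\kappa\le2m'$. Splitting $J$ at $R$ and at any $r_0\le R$ gives
\begin{equation}\label{J}
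J\le r_0^2I+2M\log\frac1{N(t,r_0)}+2M,\qquad J\le R^2I+2M .
\end{equation}
In particular $I(0)\le M/\inf A(0,\cdot)$ controls $V(0)$.

Put $\alpha=(M-M_d)/(d-1)>0$. After a time depending only on $d$, $M$ and $\inf A(0,\cdot)$, we have $V\ge\alpha t/2$ and $I\le2\beta t$. Then \eqref{VIJ} gives $J\ge\alpha^2t/(72\beta)$. Choose $r_0=\min(R,\alpha/(17\beta))$, so that $r_0^2I\le\alpha^2t/(144\beta)$. Now \eqref{J} yields
\[
\log\frac1{N(t,r_0)}\ge\frac{\alpha^2t}{288\,\beta M}-1 ,
\]
which is (a).

\step{Integrated decay.} The next estimate uses a multiplier of the kind employed by Holzegel and Smulevici for small perturbations of the black hole \cite{hs2}. No smallness is needed here, because the nonlinear term has a good sign. From \eqref{eqs} and \eqref{jt},
\[
\partial_t\big((P-m)j\big)=(Fm')'+(P-m)\big(F(\kappa^2-j^2)-(d-1)S\big)\ge(Fm')'-\frac{d-1}r\,Fm' .
\]
Multiply by $\eta r^{-d}$, where $\eta(r)$ increases smoothly from $0$ for $r\le r_0/2$ to $1$ for $r\ge r_0$. This gives
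\[
\frac d{dt}\int_0^\infty\eta r^{-d}(P-m)j\,dr\ge\int_0^\infty\big(\eta r^{-d-1}-\eta'r^{-d}\big)Fm'\,dr .
\]
The integral on the left is bounded, because $|(P-m)j|\le m'$. The term with $\eta'$ is $O(e^{-\gamma t})$ by (a). Therefore
\begin{equation}\label{mor}
\int_0^\infty\!\!\int_{r_0}^\infty r^{-d-1}Fm'\,dr\,dt<\infty .
\end{equation}

To remove the weight at infinity, fix $R_1\ge\max(R,\sqrt2)$ so large that $2M/R_1^d\le\log2$. For $r\ge R_1$ we then have $N\ge1/2$ and
\[
rP'N-(d-1)G=N\big(r^d-r^{d-2}+(d-1)m\big)\ge r^d/4 .
\]
Let $\mu=\int_{R_1}^\infty r^d\kappa\,dr\le2M$ and $\mu_1=\int_{R_1}^{2R_1}r^d\kappa\,dr$. By \eqref{mor}, $\mu_1$ is integrable in $t$.

Take $\psi$ increasing from $0$ for $r\le R_1$ to $1$ for $r\ge2R_1$. Hardy's inequality on $[R_1,\infty)$ gives $|V_\psi|\le C\mu$. On the same interval $\phi^2\le C\mu$, by integrating $\Phi$ from infinity. So \eqref{vir} implies
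\[
\dot V_\psi\ge\tfrac14(\mu-\mu_1)-C\mu_1-C\sqrt{\mu\mu_1}\ge\tfrac18\mu-C'\mu_1 .
\]
Hence $\mu$ is integrable in $t$, and so is $M-m(t,R_1)\le2\mu$.

\step{The endstate.} Fix $r>R_M$. On $[r,\infty)$ we have $P-m\ge P-M>0$, and
\[
0\le\delta\le\frac{M-m(t,r)}{P(r)-M}.
\]
So $F/(1+r^2)$ has a positive lower bound there which is independent of $t$. Thus outgoing rays escape. Moreover, \eqref{mor} and the previous step show that $M-m(t,r)$ is integrable in $t$.

For $r_1>r$, the function $\int_r^{r_1}(M-m)\,dr$ is integrable in $t$. It is also Lipschitz in $t$, because $|m_t|\le Fm'$. So it tends to zero, and by monotonicity $m(t,r_1)\to M$. This proves (b).

Now let $r_0\le r<R_M$. Since $m<P$, the mass outside $r$ is at least $M-P(r)>0$. Since $G$ increases with $r$ and $G\le P$,
\[
\big(M-P(r)\big)\,G(t,r)\le\int_r^{R_1}Gm'\,dr+P(r)\big(M-m(t,R_1)\big).
\]
The right side is integrable in $t$. Hence $\int_0^\infty G(t,r)\,dt<\infty$ for every $r<R_M$, the case $r<r_0$ being covered by (a). In a shell $0<r_1\le r\le r_2<R_M$, causal curves satisfy $|dr/dt|\le F\le r_1^{2-d}G(t,r_2)$. So they cannot cross the shell at late times. This proves (c) and completes the proof of Theorem~\ref{t1}.\qed

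\section*{Absence of collapse in $\mathrm{AdS}_3$ above the mass gap}

From now on $d=2$. Define
\[
a(y)=\frac{y\cosh y-\sinh y}{\sinh^2y},\qquad M_*=1+\max_{y>0}a(y)^2\approx1.096 .
\]
Taking $y=\log5$, where $\cosh y=2.6$ and $\sinh y=2.4$, shows that $M_*>1.095$.

\begin{theorem}\label{t2}
Let $1<M<M_*$. For every sufficiently large $n$ there is a smooth solution of mass $M$ with $\phi=e^{i\omega t}u(r)$, where $u$ is real and has $n$ zeros. Its metric is static and has no horizon.
\end{theorem}

\begin{theorem}\label{t3}
Let $1<M<M_*$. There is a constant $a_0>0$, depending only on $M$, with the following property. For every $T$ there is a real solution of mass $M$, with smooth compactly supported data, such that $A\ge a_0$ and $N\ge a_0$ everywhere for $0\le t\le T$.
\end{theorem}

By Theorem~\ref{t1}(a), both statements are false for $M>1+e^{-2}$. Boson stars in three dimensions have been studied before, numerically or in the limit of strong self-interaction \cite{ss,ar,scm}. I do not know of earlier massless nonrotating examples with $M>1$.

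Both proofs use Burnett's principle that rapidly oscillating fields gravitate like null dust \cite{bu}. I therefore begin with the limiting configuration.

\step{Null dust stars.} By a \emph{null dust star} I mean a positive solution on $[0,\infty)$ of
\begin{equation}\label{dust}
F'=2rN,\qquad F^2N'=EN,\qquad F(0)=N(0)=e^{-\ell},\qquad N(\infty)=1,
\end{equation}
where $E>0$ is a constant. With $\kappa=N'/N$ and $f=F/N$, it satisfies the constraints in \eqref{eqs}, as well as \eqref{mass}, \eqref{kt} and \eqref{jt}, with $j=S=0$. It describes two radial streams of radiation in equilibrium. A four-dimensional analogue, which has a singular center, appears in \cite{ge}.

The mass can be computed exactly. The reason is that the $(t,r)$ part of the metric has constant curvature, as in the reduction of three-dimensional gravity to Jackiw-Teitelboim gravity \cite{ao}.

\begin{lemma}\label{l3}
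The function $a(y)/\sinh y$ decreases strictly from $1/3$ to $0$ on $(0,\infty)$. A null dust star with $\ell>\log3$ has mass $\mathcal M(\ell)=1+a(y)^2$, where $a(y)/\sinh y=e^{-\ell}$.
\end{lemma}

\begin{proof}
We have $a(y)/\sinh y=\int_0^yz\sinh z\,dz\big/\int_0^y3\sinh^2z\cosh z\,dz$. The ratio of the integrands, $2z/(3\sinh2z)$, decreases from $1/3$ to $0$. This proves the first claim.

Let $s=\int_0^rdr/F\in[0,L)$ and $\Omega^2=FN$. From \eqref{dust},
\[
(\log\Omega)_s=rN+\frac E{2F},\qquad(\log\Omega)_{ss}=\Omega^2,\qquad r_{ss}=2\Omega^2r .
\]
The first integral of the middle equation is
\[
(\log\Omega)_s^2-\Omega^2=N^2(m-1)+\frac{ErN}F+\frac{E^2}{4F^2}.
\]
Letting $r\to\infty$ shows that it equals $M-1$.

Suppose first that $M-1=a^2$ with $a>0$, and put $\xi=L-s$. Since $\Omega\to\infty$ as $\xi\to0$, we have $\Omega=a/\sinh a\xi$. The function $\zeta=(a\xi\coth a\xi-1)/a^2$ solves $\zeta_{ss}=2\Omega^2\zeta$, so the Wronskian $\zeta r_s-r\zeta_s$ is constant. At infinity $r\xi\to1$, $r_s/r^2\to1$ and $\zeta\sim\xi^2/3$, so the constant is $1$.

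At the center $r=0$ and $r_s=\Omega=e^{-\ell}$. With $y=aL$ this gives
\[
\frac{y\coth y-1}{a^2}\cdot\frac a{\sinh y}=1,\qquad e^{-\ell}=\frac a{\sinh y},
\]
which are the asserted formulas.

If $M=1$, the same computation with $\Omega=1/\xi$ gives $e^{-\ell}=1/3$. If $M<1$, the computation with trigonometric functions gives $e^{-\ell}=(\sin y-y\cos y)/\sin^3y$ for some $0<y<\pi$. This is at least $1/3$, because $z\sin z\ge\sin^2z\cos z$ on $[0,\pi]$. Both cases contradict $\ell>\log3$.
\end{proof}

\step{Highly excited modes.} For $\phi=e^{i\omega t}u(r)$ we have $j=0$, and the equations reduce to $F'=2rN$, $N'=\kappa N$ and
\begin{equation}\label{sl}
(rFu')'+\frac{\omega^2r}Fu=0,\qquad\kappa=r\Big(u'^2+\frac{\omega^2u^2}{F^2}\Big).
\end{equation}

Let $N$ be any continuous function with $e^{-\ell_2}\le N\le1$, and put $F=N(0)+\int_0^r2rN\,dr$. Then $e^{-\ell_2}\le F/(1+r^2)\le1$. So the quadratic forms $\int rFu'^2dr$ and $\int ru^2F^{-1}dr$ are equivalent to those of AdS. Hence the Dirichlet problem \eqref{sl} has discrete simple spectrum, with $\omega_n\ge e^{-\ell_2}(2n+2)$. The $n$-th eigenfunction has $n$ zeros. Up to normalization it depends continuously on $N$, from the uniform norm to the energy norm.

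\begin{lemma}\label{l4}
Normalize the $n$-th eigenfunction by $\int_0^\infty\kappa\,dr=1$. There is a constant $C_0$, depending only on $\ell_2$, such that $\kappa\le C_0(1+r^2)^{-2}$ for large $n$. The oscillation of $F^2\kappa$ on any compact subset of $(0,\infty)$ tends to zero as $n\to\infty$. Both statements are uniform in $N$.
\end{lemma}

\begin{proof}
In the coordinate $s=\int_0^rdr/F\in[0,L)$, which is uniformly bi-Lipschitz to $x$, we have
\[
(ru_s)_s+\omega^2ru=0,\qquad E:=F^2\kappa=r(u_s^2+\omega^2u^2).
\]
Put $b=F/r$ and $D=\min(s,L-s)$. Then $b\le C/D$ and $|b_s|=F|2N-F/r^2|\le C/D^2$. Differentiation gives
\[
E_s=br(\omega^2u^2-u_s^2),\qquad(E+b\,ruu_s)_s=b_s\,ruu_s .
\]
Since $|ruu_s|\le E/(2\omega)$, the second identity shows that, for a large fixed $K$,
\begin{equation}\label{flat}
|\log E(s)-\log E(L/2)|\le\frac C{\omega D}\qquad\text{when }\omega D\ge K .
\end{equation}
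The first identity gives $|E_s|\le CE/D$. So $E$ is comparable to $E(L/2)$ also when $1/2\le\omega D\le K$.

It remains to treat the two ends. Put $s_0=1/(2\omega)$. Near the center, $E/r$ is nonincreasing, so $|u|\le|u(0)|$. Since $r$ increases, the equation then gives $|u_s|\le\omega^2s|u(0)|$. Hence $|u(s_0)|\ge\frac78|u(0)|$, and on $[0,s_0]$
\[
E\le r(s_0)\,\omega^2u(0)^2\le2E(s_0).
\]

Near infinity put $p=ru_s$. Finite energy implies $u=O(L-s)$, so $p_s=-\omega^2ru$ is bounded. Let $\bar p$ be the supremum of $|p|$ on $[L-s_0,L)$. Since $r$ increases and $u$ vanishes at $L$, we have $|ru|\le(L-s)\bar p$ there. Hence $p$ varies by at most $\bar p/8$, and
\[
E\le\frac{5\bar p^2}{4\,r(L-s_0)}\le2E(L-s_0).
\]

Thus $E\le CE(L/2)$ everywhere. By \eqref{flat} and the normalization $\int EF^{-2}dr=1$, the number $E(L/2)$ is bounded. Both claims follow.
\end{proof}

\step{Proof of Theorem~\ref{t2}.} By Lemma~\ref{l3} we can choose $\log3<\ell_1<\ell_2$ with $\mathcal M(\ell_1)<M<\mathcal M(\ell_2)$. Let $\mathcal K$ be the set of locally Lipschitz functions $\theta$ with
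\[
\theta(0)=1,\qquad\theta(\infty)=0,\qquad0\le-\theta'\le C_0(1+r^2)^{-2}.
\]
This set is convex and compact in the uniform norm.

Given $(\ell,\theta)\in[\ell_1,\ell_2]\times\mathcal K$, put $N=e^{-\ell\theta}$. Let $M[N]$ be the right side of \eqref{mass}, and let $\kappa$ be as in Lemma~\ref{l4}. Define $\hat\theta=\int_r^\infty\kappa\,dr$, and let $\hat\ell$ be the point of $[\ell_1,\ell_2]$ nearest to $\ell+M-M[N]$. For large $n$ this is a continuous map of $[\ell_1,\ell_2]\times\mathcal K$ into itself. By Schauder's theorem it has a fixed point $(\ell^{(n)},\theta_n)$.

After multiplying the eigenfunction by $\sqrt{\ell^{(n)}}$ we have $N'=\kappa N$, so the fixed point solves the field equations. The usual bootstrap at the regular singular points $x=0$ and $x=\pi/2$ shows that the solution is smooth. It satisfies $A,N\ge e^{-\ell_2}$.

It remains to check the mass $M[N_n]$. Every subsequence of fixed points has a further subsequence converging to some $(\ell,\theta)$. By Lemma~\ref{l4} the limit solves \eqref{dust}. By dominated convergence and Lemma~\ref{l3}, $M[N_n]\to\mathcal M(\ell)$ along this subsequence.

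Now $\ell^{(n)}=\ell_1$ requires $M[N_n]\ge M$, and $\ell^{(n)}=\ell_2$ requires $M[N_n]\le M$. By the choice of $\ell_1$ and $\ell_2$, neither can happen for infinitely many $n$. So for large $n$ the value $\ell^{(n)}$ is interior, and then $M[N_n]=M$.\qed

\step{Proof of Theorem~\ref{t3}.} The previous proof also produced, in the limit, a null dust star of mass $M$. Mark its variables with a star. I will show that suitable real solutions follow it on any fixed interval $[0,T]$.

Choose cutoffs $\eta_n\in C_c^\infty(0,\infty)$ with $0\le\eta_n\uparrow1$, and take the data
\[
\phi=0,\qquad\Pi=\alpha_n\eta_n\,(2\kappa_*/r)^{1/2}\cos nr .
\]
For a fixed amplitude $\alpha$ in place of $\alpha_n$, the initial lapse converges uniformly to $N_*^{\alpha^2}$, and the masses converge. The mass \eqref{mass} is continuous and strictly increasing in $\alpha$. So we can choose $\alpha_n\to1$ such that the mass is exactly $M$. Then $m_n(0,\cdot)\to m_*$ pointwise.

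By Lemma~\ref{l1} these solutions are global. On $[0,T]$ the functions $A$, $N$ and $c$ are bounded below independently of $n$. In what follows constants may depend on $T$ but not on $n$, and I usually omit the index $n$.

First, the field itself stays small. Let $q=\int_0^rr\Pi\,dr$, so that $q_t=rF\phi'$ and $\phi_t=Fq'/r$. The functional
\[
\mathcal E=\int_0^\infty\Big(r\phi^2+\frac{q^2}r\Big)\frac{dr}F
\]
changes only through the time dependence of $F$. So $\dot{\mathcal E}\le2\sqrt M\,\mathcal E$ by \eqref{low}. Initially $q\to0$ pointwise and $|q|\le C\min(r,1)$, so $\mathcal E(0)\to0$. Hence
\begin{equation}\label{small}
\sup_{[0,T]}\int_0^\infty\frac{r\phi^2}{1+r^2}\,dr\to0\qquad(n\to\infty).
\end{equation}

Next I derive a wave equation for the mass function. Put
\[
W=-(1+r^2)\log A,\qquad B=A^{-1}-1+\log A .
\]
As a function of $m$, $W$ is bi-Lipschitz, uniformly in $r$. It equals $0$ at the center and $M$ at infinity. From \eqref{eqs},
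\begin{equation}\label{W}
W_t=(1+r^2)Fj,\qquad W'=(1+r^2)\kappa-2rB,\qquad mN'=FB'+\frac{2rF(1-A)^2}{(1+r^2)A^2}.
\end{equation}

Let $s=\int_0^rdr/F_*\in[0,L)$. Fix $t_1\le T$ and $v_1\in C_c^\infty(0,L)$ with $|v_1|\le1$. Let $v$ solve $v_{tt}=v_{ss}$, with $v=0$ at $s=0,L$, and with $v=0$, $v_t=v_1$ at $t=t_1$. By d'Alembert's formula, $|v_t|,|v_s|\le1$ and $|v|\le L$.

Multiply \eqref{jt} by $\chi=(1+r^2)v$ and integrate over $0\le t\le t_1$, noting that $j=0$ at $t=0$. Use
\[
(F'\chi-F\chi')\kappa=2rv\,mN'-(1+r^2)Fv'\kappa,
\]
then \eqref{W}, and integrate the term with $B'$ by parts. The result is
\begin{equation}\label{weak}
\iint\Big(\frac{c_*}cv_tW_t-\frac c{c_*}v_sW_s\Big)ds\,dt+\iint\Big(Z_0v+Z_1\frac c{c_*}v_s\Big)dx\,dt=\iint\chi S\,dr\,dt,
\end{equation}
where
\[
Z_0=-2(1+r^2)(F+2r^2N)B+\frac{4r^2F(1-A)^2}{A^2},\qquad Z_1=-4r(1+r^2)B .
\]
The null dust star satisfies the same identity with right side zero.

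Recall that $1-A=m/(1+r^2)$, $F=(1+r^2)c$ and $N=c/A$, and note that $B/(1-A)^2$ is smooth in $A$. So $Z_0$ and $Z_1$ are bounded Lipschitz functions of $(m,c)$, uniformly in $r$.

The right side of \eqref{weak} tends to zero as $n\to\infty$. To see this, note that
\begin{equation}\label{logc}
\log c=-\int_x^{\pi/2}2\sin x\cos x\,\frac mA\,dx ,
\end{equation}
and likewise for $c_*$. So $s$ is a $C^2$ function of $x$ on $[0,\pi/2]$. Therefore $\psi=\chi/r=v/(\sin x\cos x)$ has bounded first derivatives in $(t,x)$. By \eqref{pt},
\[
\iint\chi S\,dr\,dt=-\iint r\phi\,(\psi_t\Pi-c\,\psi_x\Phi)\,dr\,dt .
\]
This tends to zero by \eqref{small}, because $\int(1+r^2)\kappa\,dr=\int m'A^{-1}dr\le C$.

Let $\Delta_n(t)=\int|m_n-m_*|\,dx$. By \eqref{logc}, $\sup_x|c-c_*|\le C\Delta_n$. By \eqref{W}, $\int(|W_t|+|W_s|)\,ds\le C$. So replacing $c$ by $c_*$ in the first integral of \eqref{weak} costs at most $C\int_0^{t_1}\Delta_n\,dt$. The second integral differs from its value for the star by at most the same amount.

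Now subtract the identity for the star and integrate by parts. Since $v_{tt}=v_{ss}$ and $W-W_*$ vanishes at $s=0,L$, we obtain
\begin{equation}\label{dual}
\Big|\int_0^L(W_n-W_*)(t_1,s)\,v_1(s)\,ds\Big|\le C\int_0^{t_1}\Delta_n\,dt+o(1).
\end{equation}
Here $C$ does not depend on $v_1$, and $o(1)\to0$ as $n\to\infty$ for fixed $v_1$ and $t_1$.

The functions $m_n$ are bounded and monotone in $x$, and $\int|\partial_tm_n|\,dx\le M$. So they are relatively compact in $C([0,T];L^1(dx))$. Let $m$ be any limit point, and let $\Delta(t)=\int|m-m_*|\,dx$. Pass to the limit in \eqref{dual}, and then take the supremum over $v_1$. This gives $\Delta(t_1)\le C\int_0^{t_1}\Delta\,dt$, so $\Delta=0$.

Hence $\Delta_n\to0$ uniformly on $[0,T]$, and $c_n\to c_*$ uniformly. Since $\min(A,N)\ge c$ and $c_*\ge N_*(0)$, the theorem holds with $a_0=N_*(0)/2$ and $n$ large.\qed

\section*{Concluding remarks}

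In every dimension, the islands of stability of the spherically symmetric massless scalar field end below an explicit mass. In $\mathrm{AdS}_3$ with a complex field, the mass above which all solutions collapse lies between $M_*\approx1.096$ and $1+e^{-2}\approx1.135$. It is therefore strictly larger than the threshold for the existence of black holes. Several questions remain open.

\begin{itemize}
\item Is $M_*$ the exact threshold in $d=2$? I expect so, but I have no proof. Lemma~\ref{l2} uses a single global identity, and the lapse profiles that nearly saturate it need not be close to equilibrium.

\item Is there an eternal horizonless solution with $M>1$ for a single real field? Theorem~\ref{t3} gives arbitrarily long lifetimes, but the data depend on $T$. Real time-periodic counterparts of the stars of Theorem~\ref{t2} are natural candidates. Their construction would involve small denominators.

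\item For $d\ge3$, is breakdown at a finite boundary time nongeneric? If so, generic solutions with $M>M_d$ settle down to the black hole of mass $M$.

\item The proofs of parts (b) and (c) of Theorem~\ref{t1} use only that the black hole of mass $M$ exists and that $N(t,r_0)$ is integrable in $t$ for some $r_0>0$. Can this integrability be proved for an open set of small smooth data in $d\ge3$, for instance with a virial weight adapted to the turbulent cascade?
\end{itemize}

\begin{thebibliography}{99}\small
\bibitem{b} P. Bizo\'n, \emph{Is AdS stable?}, Gen. Relativ. Gravit. 46, 1724 (2014), arXiv:1312.5544.
\bibitem{br} P. Bizo\'n, A. Rostworowski, Phys. Rev. Lett. 107, 031102 (2011).
\bibitem{bj} P. Bizo\'n, J. Ja\l mu\.zna, Phys. Rev. Lett. 111, 041102 (2013).
\bibitem{mos} G. Moschidis, \emph{A proof of the instability of AdS for the Einstein-massless Vlasov system}, Invent. Math. 231, 467 (2023).
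\bibitem{c} S. Cicortas, \emph{Weak cosmic censorship for the circularly symmetric Einstein-scalar field system in $2+1$ dimensions}, arXiv:2605.19143.
\bibitem{cr} S. Cicortas, I. Rodnianski, \emph{On critical collapse in the $(2+1)$-dimensional Einstein-scalar field system}, arXiv:2612.15843.
\bibitem{ch} D. Christodoulou, Comm. Pure Appl. Math. 44, 339 (1991).
\bibitem{mr} M. Maliborski, A. Rostworowski, Phys. Rev. Lett. 111, 051102 (2013).
\bibitem{bll} A. Buchel, S. L. Liebling, L. Lehner, Phys. Rev. D 87, 123006 (2013).
\bibitem{pc} F. Pretorius, M. W. Choptuik, Phys. Rev. D 62, 124012 (2000).
\bibitem{slms} E. da Silva, E. Lopez, J. Mas, A. Serantes, \emph{Collapse and revival in holographic quenches}, arXiv:1412.6002.
\bibitem{jg} J. Ja\l mu\.zna, C. Gundlach, \emph{Critical collapse of a rotating scalar field in $2+1$ dimensions}, arXiv:1702.04601.
\bibitem{hs1} G. Holzegel, J. Smulevici, Ann. Henri Poincar\'e 13, 991 (2012).
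\bibitem{gl} R. T. Glassey, J. Math. Phys. 18, 1794 (1977).
\bibitem{hs2} G. Holzegel, J. Smulevici, \emph{Stability of Schwarzschild-AdS for the spherically symmetric Einstein-Klein-Gordon system}, Commun. Math. Phys. 317, 205 (2013), arXiv:1103.3672.
\bibitem{ss} K. Sakamoto, K. Shiraishi, \emph{Boson stars with large self-interaction in $(2+1)$ dimensions: an exact solution}, arXiv:gr-qc/9804067.
\bibitem{ar} D. Astefanesei, E. Radu, Nucl. Phys. B 665, 594 (2003).
\bibitem{scm} S. Stotyn, M. Chanona, R. B. Mann, \emph{Numerical boson stars with a single Killing vector II: the $D=3$ case}, arXiv:1309.2911.
\bibitem{bu} G. A. Burnett, J. Math. Phys. 30, 90 (1989).
\bibitem{ge} L. \'A. Gergely, \emph{Spherically symmetric static solution for colliding null dust}, arXiv:gr-qc/9809024.
\bibitem{ao} A. Ach\'ucarro, M. E. Ortiz, Phys. Rev. D 48, 3600 (1993).
\end{thebibliography}

\end{document}
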